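# Three connected summands from surgery on a knot force the slope ±6

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the two summands conjecture for every slope other than ±6: if $r\ne\pm6$, then $r$-surgery on a knot in $S^3$ has at most two prime summands. We also prove the cabling conjecture for every reducible surgery that has no summand of the form $L(l,1)$.

## 1. Introduction

The cabling conjecture of González-Acuña and Short [GS] says that a nontrivial knot $K\subset S^3$ with a reducible surgery $S^3_r(K)$ is a cable knot. Torus knots count as cables. A reducible surgery on a cable knot has exactly two prime summands [Mo, Go, GL1, Sc]. So the cabling conjecture implies the *two summands conjecture*: no surgery on a knot has more than two prime summands.

The best previous results are as follows.

* A reducing slope is a nonzero integer, and the surgery has a lens space summand (Gabai [Ga], Gordon–Luecke [GL1, GL2]). If $K$ is not a cable, then $|r|\le 2g(K)-1$ (Matignon–Sayari [MS]).
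* The cabling conjecture holds when the surgery is a connected sum of lens spaces (Greene [Gre]). It also holds for various classes of knots, including satellites [Sc], knots of bridge number at most five [Gro], and thin knots [De, BD].
* A surgery with more than two prime summands is a sum of two lens spaces and a prime homology sphere (Sayari [Sa], Valdez Sánchez [VS], Howie [H1]). In that case $|r|$ is at most the bridge number of $K$ (Zufelt [Zu], improving [H2]), and $K$ is not slice (Meier [Me]).

Our results make no assumption on the complexity of the knot. Homeomorphisms need not preserve orientation, and $S^3$ and $S^1\times S^2$ are not counted as lens spaces.

**Theorem A.** *If $S^3_r(K)$ has more than two prime summands, then $r=\pm6$. Hence $S^3_r(K)\cong\mathbb{RP}^3\# L(3,1)\# Y$ with $Y$ a homology sphere.*

**Theorem B.** *If $K$ is nontrivial and not a cable, and $S^3_r(K)$ is reducible, then $S^3_r(K)$ has a summand $L(l,1)$ for some $l\ge2$.*

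For example, only cable knots have a surgery $L(5,2)\#Y$ with $Y$ a nontrivial homology sphere. Neither conjecture is settled completely here. The slopes $\pm6$ and the summands $L(l,1)$ remain open.

**Method.** We use graphs of intersection, with two reducing spheres as in [H2, Zu]. Section 3 adapts Hoffman's argument with two-cornered faces [Hof], in the form given by Lee, Oh and Teragaito [LOT]. Section 4 reworks Gordon and Luecke's construction of a great web [GL2] to obtain an extra property, Proposition 4.1(iii).

The main new step is in Sections 5 and 6. The web has a Scharlemann cycle on its outer boundary, and the edges at the vertices of this cycle obey a one-sided restriction. If the cycle has length at least four, this forces more than half of the edges at some vertex of the reducing sphere to be parallel. Such a long family is incompatible with a second lens space summand. Unless the lens space is $L(l,1)$, it also produces an impossible planar surface in the exterior of an auxiliary genus one knot.

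## 2. Setting

Throughout, $K$ is nontrivial and not a cable, $M$ is its exterior, $Z=S^3_r(K)$ is reducible, and $K^*\subset Z$ is the core of the surgery solid torus. For a sphere $S\subset Z$ put $|S|=|S\cap K^*|$.

By the results above, $H_1(Z)$ is finite cyclic and every sphere separates. Either $Z$ has two prime summands, exactly one of them a lens space, or $Z=L\#L'\#Y$ with $L,L'$ lens spaces of coprime orders and $Y$ a homology sphere. In particular the summands are pairwise non-homeomorphic. A reducing sphere has $|S|\ge4$, since $|S|=2$ would make $K$ a cable. We also use the consequence of geometrization that a closed orientable 3-manifold with finite cyclic fundamental group is $S^3$ or a lens space.

### The spheres

Take the $\mathbb Z/2$-vector space with the prime summands as basis, and divide by the sum of all basis elements. A connected summand $N$ of $Z$ has a class $[N]$ in this space. The class $[S]$ of a sphere is the class of either side. Surgery on $S$ along a disc gives two spheres whose classes add up to $[S]$.

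If $Z$ has two summands, let $\mathcal S$ be a reducing sphere $S$ with $|S|$ minimal.

If $Z$ has three, let $\mathcal S=S\cup S^*$, where $S,S^*$ have distinct nonzero classes and $|S|+|S^*|$ is minimal. We may take them disjoint. Indeed, suppose they meet. Among the innermost discs on either sphere, choose one meeting $K^*$ least often, say $D\subset S$. Surgery on $S^*$ along $D$ gives two spheres, each meeting $K^*$ at most $|S^*|$ times. One of them has class outside $\{0,[S]\}$, and it meets $S$ in fewer circles.

For a component $S$ of $\mathcal S$, let $W_S$ be the span of the classes of all spheres $S'$ with $|S'|<|S|$. By minimality, $W_S=0$ if $S$ is the only component or if $|S|\le|S^*|$. With two components, we always have $W_S\subset\{0,[S^*]\}$. Thus
$$[S]\notin W_S. \tag{2.1}$$
It follows that $P=\mathcal S\cap M$ is incompressible. It has no annulus component, so it is also boundary-incompressible.

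### The graphs

Gabai's thin position lemma [Ga, §4A], applied as in [H2, Zu], gives a sphere $\widehat Q\subset S^3$ meeting $K$ with the following properties. Put $Q=\widehat Q\cap M$. Each component of $\partial P$ meets each component of $\partial Q$ once, and no arc of $P\cap Q$ is boundary-parallel in $P$ or $Q$. We may assume that no circle of $P\cap Q$ bounds a disc in $Q$.

The arcs of $P\cap Q$ are the edges of graphs $G_P\subset\mathcal S$ and $G_Q\subset\widehat Q$, whose fat vertices are the discs $\mathcal S-P$ and $\widehat Q-Q$. Neither graph has a monogon face. Write $V=\widehat Q\cap K$ for the vertex set of $G_Q$.

Each pair $(x,u)$, with $x$ a vertex of $G_P$ and $u\in V$, is the end of exactly one edge. Give each vertex its sign of intersection with $K^*$ or $K$. The *character* of $(x,u)$ is $\operatorname{sign}(x)\operatorname{sign}(u)$. The **parity rule** says that the two ends of an edge have opposite characters.

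For a component $S$ put $p=|S|$, and let $G_Q(S)$ consist of $V$ and the edges lying on $S$. Number the vertices on $S$ by $\mathbb Z/p$ along $K^*$. Their signs alternate. These numbers are the *labels* of the ends in $G_Q(S)$. The sphere cuts the surgery solid torus into 1-handles $H_x$, where $H_x$ runs from vertex $x$ to vertex $x+1$.

The boundary of a face consists of *corners*, which lie on vertices, and *sides*, which lie on edges. A disc face of $G_Q(S)$ is *positive* if its vertices all have the same sign. Its boundary reads a positive word in the $H_x$. A *Scharlemann face* is a positive face whose corners are all $(x,x+1)$ for one $x$.

We use two further published results.

**Gordon–Luecke** [GL2]. *Let $P$ be a connected, incompressible, boundary-incompressible planar surface with nonmeridional boundary in the exterior of a nontrivial knot, and choose $Q$ as above. Then $G_Q$ has a Scharlemann face. Consequently the surgery along the slope of $\partial P$ has a lens space summand.*

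**Parry** [Pa]. *Let $A\subset\mathbb Z^n$. Suppose that $\sum|a_i|\ge2$ for all $a\in A$, and that for each $x\in\mathbb R^n$ some $a\in A$ has $a_ix_i\ge0$ for all $i$. Then $\mathbb Z^n/\langle A_0\rangle$ has nontrivial torsion for some $A_0\subset A$.*

## 3. Consequences of minimality

Fix a component $S$ of $\mathcal S$. Two edges joining the same two distinct vertices cut the complement of those vertices in $S$ into two discs. We call such discs *lunes*. The edges of a Scharlemann face with $l$ sides cut out $l$ lunes.

**Lemma 3.1.**

(a) *All Scharlemann faces of $G_Q(S)$ have the same corner, which we number $(1,2)$. They determine the same lens space summand $L_S$, whose order is their number of sides. If $\mathcal S=S\cup S^*$, then $L_S\ne L_{S^*}$.*

(b) *Suppose two positive faces involve only two handles, neither of them $H_1$. If their words present a cyclic group on these two generators, then they are the same cyclic word.*

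(c) *Each of the $l$ lunes of a Scharlemann face contains at most $p/2-1$ vertices.*

*Proof.* A *system* consists of $k$ handles on one side of $S$ and $k$ disc faces involving only these handles, such that the face boundaries together do not separate the surface obtained by tubing $S$ along the handles.

A neighbourhood of $S$, the handles and the faces is a twice-punctured closed manifold $N$. The words of the faces present $\pi_1N$. One boundary sphere is parallel to $S$, and the other meets $K^*$ in $p-2k$ points. Hence
$$[N]\in[S]+W_S .$$
So $N\ne S^3$. If $\pi_1N$ is cyclic, then $N$ is a lens space, because $H_1(Z)$ is finite.

A Scharlemann face exists and forms a system. So the class of a component of $\mathcal S$ with fewest vertices is the class of a lens space summand. In the case of three summands, it follows that $[L]+[L']=[Y]\notin W_S$. In either case, therefore, only one lens space summand has its class in $[S]+W_S$. The two components give different summands, since $[S^*]\notin\{0,[S]\}$.

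Systems using disjoint sets of handles give distinct summands. So they cannot both have cyclic groups. This proves (a).

It also shows that two distinct faces as in (b) do not form a system. Their boundaries are nonseparating curves on a genus two surface whose union separates. They therefore cobound an annulus, which proves (b).

For (c), suppose a lune contains $n$ vertices. Take the complementary disc in $S$, together with $H_1$ and the Scharlemann face. A neighbourhood of this union is a punctured $L_S$, whose boundary meets $K^*$ in $2(p-2-n)+2$ points. Since $[L_S]\notin W_S$, this number is at least $p$. ∎

Call $1,2$ the *poles* of $S$, and call the other labels *regular*. An *$xy$-edge* is an edge with labels $x$ and $y$.

Consider a face of a subgraph of $G_Q(S)$ whose boundary vertices all have one sign. Traverse its boundary so that labels increase along corners. A side that leaves label $a$ and arrives at label $b$ is written $a\to b$. By the parity rule $a-b$ is odd.

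We say that this side **crosses** $x$ if $x$ lies in the open cyclic interval running upwards from $b$ to $a$. If an edge has a label $x$, neither of its sides crosses $x$. Otherwise exactly one does.

**Lemma 3.2.** *Let $\Phi$ be a disc face of a subgraph of $G_Q(S)$ that has no $12$-edges. Suppose its boundary vertices have one sign, and its interior contains no vertices and no edges of $G_Q(S)$ except $12$-edges. Then every regular label is crossed by a side of $\Phi$.*

*Proof.* Suppose the regular label $x$ is not crossed. Cut the circle of labels at $x$, and regard it as an interval containing $0,1,2,3$. Corners ascend in this interval and sides descend. A corner has length one unless it is $(0,2)$, $(1,3)$ or $(0,3)$.

After a corner of length one, the next corner starts no higher than that corner did. If all corners had length one, $\Phi$ would be a monogon or a Scharlemann face with corner other than $(1,2)$. So there is a longer corner. Going round $\Phi$, we see that every corner starts at $0$, $1$ or $2$. The only possible sides are then $1\to0$, $3\to2$ and $3\to0$. Hence all the longer corners are $(0,3)$.

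The $12$-edges therefore cut $\Phi$ into Scharlemann faces and *two-cornered faces*, whose corners are $(0,1)$ and $(2,3)$. Each $12$-edge separates faces of different kinds, and the adjacency graph is a tree. Each two-cornered face has a side $1\to2$, and so also a side $3\to0$. Call it *simple* if it has only one side $1\to2$. We exclude this configuration following [Hof] and [LOT, §4].

Since there is a $03$-edge, vertices $0$ and $3$ lie in one of the regions into which the $12$-edges of $\Phi$ cut $S$. Call this region $R$. For a Scharlemann face $\sigma\subset\Phi$, let $D_\sigma$ be its lune containing $R$. Call the two edges bounding $D_\sigma$ *good*.

The edges of two Scharlemann faces alternate around vertex $1$. This is because their boundaries are disjoint curves on the torus obtained by tubing along $H_1$, each crossing the meridian in a single direction. Hence the interior of $D_\sigma$ contains exactly one good edge of each other Scharlemann face.

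Delete the $d$ non-good edges from the tree. Among the $d+1$ resulting components, choose one in which no two-cornered face has lost an edge. It has $s\ge1$ Scharlemann faces, $2s$ edges and $s+1$ two-cornered faces. Its leaves are simple faces.

In this component choose a simple face $\varphi$, with $12$-edge $e$ on the Scharlemann face $\sigma$, so that the number of $12$-edges between $e$ and $R$ in $D_\sigma$ is least. Only $s-1$ edges of the component lie outside the closed lune $D_\sigma$. So a second two-cornered face $\varphi'$ of the component has all its edges in $D_\sigma$. If $\varphi'$ is simple, our choice implies that $R$ lies between $e$ and the $12$-edge of $\varphi'$.

Let $D$ be a disc neighbourhood in $S$ of $D_\sigma$ and the two poles. Tube $D$ along $H_0,H_2$, and compress along $\varphi,\varphi'$. We claim that the resulting component $\Delta$ containing $\partial D$ is a disc.

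This is clear if $\partial\varphi\cup\partial\varphi'$ does not separate the tubed sphere. Otherwise the two curves cobound an annulus there, so $\varphi'$ is simple. The boundaries of the vertices $0,1,2,3$ cut this annulus into rectangles. The annulus cannot lie on the side of $e$ facing $R$, since the rectangle there would have to contain vertices $0$ and $3$. So it lies on the other side and contains $\partial D$. This proves the claim.

Let $D_\sigma$ contain $n$ vertices. Then $\Delta$ meets $K^*$ at most $n-2$ times. Surgery on $S$ along $\Delta$ gives two spheres, meeting $K^*$ at most $2n\le p-2$ and at most $p-4$ times. This contradicts (2.1). ∎

Choose a point at infinity in a face of $G_Q$, so that every cycle has an inside. An *$x$-edge* is an edge with a label $x$. An *$x$-cycle* is a cycle on vertices of one sign in which each edge leaves its initial vertex at label $x$.

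**Corollary 3.3.** *If $x$ is regular, every $x$-cycle encloses a vertex of the opposite sign.*

*Proof.* Take an innermost counterexample. It encloses $w$ vertices, each joined to the cycle by a path of $x$-edges. Delete the $12$-edges, and suppose $e$ edges of $G_Q(S)$ remain inside. There are then $e-w+1$ faces inside, all discs. Only $e-w$ of their sides cross $x$. This contradicts Lemma 3.2. ∎

## 4. Construction of the web

For $X\subset V$, an *$X$-edge* is an edge of $G_Q$ with both ends on $X$. A *ghost* of $X$ is an end $(x,u)$, with $u\in X$, of an edge that is not an $X$-edge. Call a nonempty set $X$ *clean* if its vertices have one sign and no cycle of $X$-edges encloses a vertex of the opposite sign.

By Corollary 3.3,
$$\text{a clean set has a ghost at every regular label of each sphere.}\tag{4.1}$$

**Proposition 4.1.** *There is a set $X\subset V$ with the following properties, for each component $S$ of $\mathcal S$.*

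(i) *$X$ is clean.*

(ii) *$X$ has exactly one ghost at each regular label, and none at the poles.*

(iii) *If a lune bounded by two $X$-edges contains no pole in its interior, then its two corners contain no ghost of $X$.*

Parts (i) and (ii) are the known great web; see [GL2, Zu]. To obtain (iii) we must go through the construction. The types and derived types below are due to Gordon and Luecke.

### Types

Since $r$ is an integer, we can identify each component $x$ of $\partial P$ with $K$, so that $(x,u)$ corresponds to $u$.

A nonempty set $L\subset V$ cuts $K$ into *$L$-intervals*. A *type* $\tau$ on $L$ is an orientation of each interval. A point of $L$ is a *source* if $\tau$ points away from it on both sides, and a *sink* if $\tau$ points towards it on both sides.

Let $G(L)\subset G_P$ consist of all vertices, and all edges having an end $(x,u)$ with $u\in L$. A type orients every corner of $G(L)$. A disc face is *coherent* if all its corners point the same way round it. Equivalently, the product of $\operatorname{sign}(x)$ with the direction of $\tau$ relative to $K$ is the same at all its corners. The type is *free* if no disc face is coherent.

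A side is *attracting* if both adjacent corners point towards it, and *repelling* if both point away. A noncoherent disc face has a side of each kind.

**Step 1. There is a free type on $V$.**

Suppose not. Let $\mathbb Z^n$ be generated by the $V$-intervals. The boundaries of the faces that are coherent for some type, taken with both signs, satisfy Parry's hypotheses. So a set $A_0$ of disc faces gives a quotient $\mathbb Z^n/\langle A_0\rangle$ with torsion.

Surger $\widehat Q$ along the circles of intersection inside these faces. This gives a union $Q'$ of disjoint spheres, with the same vertices and edges. The group $H_1(K\cup Q')$ is the cycle space of a graph whose edges are the $V$-intervals, so it is a direct summand of $\mathbb Z^n$. Hence the union of $K$, $Q'$ and the faces in $A_0$ has torsion in $H_1$. By Alexander duality this is impossible for a subcomplex of $S^3$.

**Step 2. Derived types.**

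Let $\tau$ be free on $L$. Let $L'\subset L$ be a nonempty set containing all sources. Assume that every edge of $G_Q$ from $L'$ to $V-L'$ has its $L'$-end at a source.

Each $L'$-interval has at most one sink in its interior. Fix a sign $\epsilon$, and define a type $\tau'$ on $L'$ as follows. An interval containing a sink $a$ gets the direction $\epsilon\operatorname{sign}(a)$ relative to $K$. Every other interval keeps its direction. We claim that $\tau'$ is free.

Suppose $F$ is a $\tau'$-coherent disc face. The $e$ edges of $G(L)$ inside $F$ cut it into $e+1$ discs, each with a $\tau$-attracting side. So either one of these edges joins two sinks, or a side of $F$ is $\tau$-attracting.

All sinks inside the corners of $F$ have the same character, so the parity rule excludes the first possibility. In the second, consider the adjacent corner that $\tau'$ directs away from the side. At its initial point $\tau$ and $\tau'$ disagree. But they agree near the initial point of every $L'$-interval. So this end of the edge is not in $L'$. The other end is then at a source, and the side is not attracting. This proves the claim.

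**Step 3. Two clean sets.**

Call $L$ *admissible* if $L=V$, or if $L$ is the set of vertices inside a cycle on vertices of one sign $s$ and $L$ contains a vertex of sign $-s$. For $L=V$, choose $s$ arbitrarily. Take a smallest admissible $L$ that carries a free type $\tau$.

If a subset of $L$ has one sign and is not clean, one of its cycles encloses a smaller admissible set $L_0\subset L$. Such an $L_0$ carries no free type.

*Case 1: $\tau$ has no sources.* Let $X=Y$ be the set of vertices of $L$ of sign $-s$. The type is constant along $K$, so its restriction to any nonempty subset of $L$ is free. Hence $X$ is clean. Every edge leaving $X$ joins vertices of opposite signs in $G_Q$. By the parity rule, neither side of such an edge is attracting or repelling.

*Case 2: $\tau$ has sources.* Put $L^0=L$ and $\tau^0=\tau$. Stop at $\tau^i$ if its sources have one sign and its sinks have one sign. Otherwise, reverse $\tau^i$ if necessary so that its sinks have both signs. Let $L^{i+1}$ be its set of sources, and $\tau^{i+1}$ a derived type. This type again has sources.

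The sets shrink, so we stop at some $\tau^k$. Let $X$ be its set of sources and $Y$ its set of sinks. Reversing $\tau^{i+1}$ amounts to changing $\epsilon$. We may thus assume that each $\tau^{i+1}$ is derived directly from $\tau^i$. We show that $X$ is clean. Reversing $\tau^k$ then gives the same for $Y$.

Suppose a cycle with vertex set $C\subset X$ encloses an admissible set $L_0$. The points of $C$ are sources of every $\tau^i$, and all edges leaving $L_0$ end on $C$. We construct free types $\rho^i$, on sets containing $L_0$, with the following property.

> Each $L_0$-interval $J$ has a closed subarc $J^i$, possibly a point, containing $L^i\cap\operatorname{int}J$. On $J^i$ we have $\rho^i=\tau^i$. On the rest of $J$, the type $\rho^i$ points away from $J^i$.

Start with $\rho^0=\tau^0$ and $J^0=J$. The property implies that every source of $\tau^i$ outside $L_0$ is a source of $\rho^i$. In particular the points of $C$ are. So Step 2 applies to $\rho^i$, with $L'$ the union of $L_0$ and the sources of $\rho^i$. Let $\rho^{i+1}$ be the result, using the same $\epsilon$ as for $\tau^{i+1}$.

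Let $s_0,\dots,s_q$ be, in order, the points of the closed arc $J$ from which $\rho^i$ points away within $J$. Endpoints of $J$ are allowed. These points lie in $J^i$, and there is exactly one sink between consecutive ones. These sinks, and $s_1,\dots,s_{q-1}$, are also sinks and sources of $\tau^i$. So $J^{i+1}=[s_0,s_q]$ has the required property.

Now consider the points $s_j$ for $\rho^k$. The sinks inside $J$ lie in $Y$. The points $s_1,\dots,s_{q-1}$ lie in $X$, and the points of $C\cap J$ are among the $s_j$.

Let $\theta_J$ be the sign of $X$ if some $s_j$ has that sign, and the opposite sign otherwise. Call $s_j$ *wrong* if its sign is not $\theta_J$. A wrong point is $s_0$ or $s_q$, is not in $C$, and occurs only when $\theta_J$ is the sign of $X$. Assign to it the adjacent sink in $J$. If both $s_0$ and $s_q$ are wrong then $q\ge2$, so the assigned sinks are distinct.

Give each $J$ the direction $\theta_J$. We show that this type on $L_0$ is free, which is the desired contradiction.

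Suppose $F$ is a coherent disc face, so that $\operatorname{sign}(x)\theta_J$ has a constant value $\kappa$ on its corners. Subdivide $F$ by the graph on which $\rho^k$ is free. Each piece has a $\rho^k$-repelling side. An interior edge has two repelling sides only if it joins two sources, and has none if it ends at a sink. Therefore
$$\#\{\text{repelling sides of }F\}+\#\{\text{interior edges joining two sources}\}>\#\{\text{interior edges ending at a sink}\}.$$

Each object counted on the left has an end of character $-\kappa$. This end is an occurrence of a wrong point on a corner of $F$, and different objects give different occurrences. Corners of $F$ end only at points of $L_0\cup C$, so the assigned sink lies inside the same corner. All assigned sinks have the same character, so they lie on different edges. This contradicts the inequality.

**Step 4. Counting.**

In both cases we have a free type and clean sets $X,Y$. Count the ghosts of $X$ and of $Y$ together, so that each is counted twice in Case 1. An edge carrying $j$ ghosts has at most $2-j$ sides that are attracting or repelling. A face $F$ has at least $2\chi(F)$ such sides.

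Suppose the graph has $e$ edges and $g$ ghosts on $S$. Then $2(2-p+e)\le2e-g$, so $g\le2(p-2)$. Together with (4.1), this proves (ii) for both $X$ and $Y$.

Now take a lune as in (iii), containing $n$ vertices, $e$ edges and $g$ ghosts. Allowing for its two boundary edges, the same count gives $2(1-n+e)\le2e-g+2$. So $g\le2n$. The $n$ interior vertices already carry $2n$ ghosts, which proves (iii). ∎

## 5. The structure of the web

Fix $X$ as in Proposition 4.1, and put $v=|X|$. Identify $X$ with $\mathbb Z/v$ in the order given by $K$. The *position* of an end $(x,u)$ is $u\in\mathbb Z/v$.

Let $\Lambda\subset G_Q$ consist of $X$ and all $X$-edges. Fix a component $S$, and write $p=2m$. Let $\Lambda_S=\Lambda\cap G_Q(S)$, and let $\Lambda^\circ$ be $\Lambda_S$ with its $12$-edges deleted. Let $\Gamma$ be the graph on $S$ formed by the edges of $\Lambda_S$. It is bipartite, and its regular vertices have valence $v-1$.

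**Lemma 5.1.** *The graph $\Lambda^\circ$ is connected. All ghosts of $X$, and all vertices of $V-X$, lie in the unbounded face of $\Lambda$. For each regular label $x$, every bounded face of $\Lambda^\circ$ has exactly one side crossing $x$, and the unbounded face has none.*

*Proof.* By Corollary 3.3, the $v-1$ $x$-edges of $\Lambda_S$ form a spanning tree. They lie in $\Lambda^\circ$.

Add to $X$ all vertices in bounded faces of $\Lambda$. The resulting set is clean, and its ghosts are the ghosts of $X$ in the unbounded face. By (4.1), these are all the ghosts of $X$. So the added vertices have no edges to $X$. If there were any added vertices, their $x$-edges would contain a cycle contradicting Corollary 3.3.

If $\Lambda^\circ$ has $e$ edges, it has $e-v+1$ bounded faces. It also has exactly $e-v+1$ sides crossing $x$. By Lemma 3.2 each bounded face has at least one of them. ∎

### The outer boundary

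Walk around the unbounded face of $\Lambda^\circ$, cutting its corners at the ghosts belonging to $S$. No side crosses a regular label. So each side is $3\to0$, or $z+1\to z$ with $z\ne1$. Each corner is therefore $(0,3)$, or $(z,z+1)$ with $z\ne1$.

Only a ghost takes the walk past a regular label, and each regular label has exactly one ghost. This gives the following description.

* If $g$ and $g+1$ are regular, the part of the walk from ghost $g$ to ghost $g+1$ consists of corners $(g,g+1)$ joined by sides $g+1\to g$. Call it the *$g$-sector*.
* The part from ghost $0$ to ghost $3$ consists of corners $(0,1)$, $(2,3)$ and $(0,3)$. At least one corner $(0,3)$ occurs, because a corner $(0,1)$ must be followed by a side $1\to0$.

The $12$-edges at the corners $(0,3)$ bound Scharlemann faces. These are disjoint polygons inscribed in the unbounded face. Choose one, $\sigma$, whose corners are consecutive among the corners $(0,3)$ of this part of the walk. Write its vertices in order as $a_1,\dots,a_l$, and put $\Sigma=\{a_1,\dots,a_l\}$. Thus $l$ is the order of $L_S$.

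For $t<l$, the edge from $(2,a_t)$ to $(1,a_{t+1})$ cuts off a bounded face $\varphi_t$ of $\Lambda_S$. Starting at $a_t$, it reads
$$\varphi_t=H_2^{\,i_t}H_0^{\,j_t},\qquad i_t,j_t\ge1. \tag{5.1}$$
In particular there is a $03$-edge. Hence one lune of $\sigma$ contains both $0$ and $3$, and Lemma 3.1(c) gives $m\ge3$.

### Shifts and families

**Lemma 5.2.** *For fixed $x,y$, every edge of $\Gamma$ from an end $(x,u)$ to an end $(y,u')$ has the same* shift *$u'-u\in\mathbb Z/v$.*

*Proof.* Take two such edges. The poles are joined by an edge, so one of the two lunes has no pole in its interior. By Proposition 4.1(iii), its corners contain no ghosts.

Suppose the interiors of these corners contain $n_x$ and $n_y$ positions. Since $\Gamma$ is bipartite and the interior vertices have valence $v-1$, we have $n_x\equiv n_y\pmod{v-1}$. Both numbers are at most $v-2$, so they are equal. As $x$ and $y$ have opposite signs, the direction of $K$ leads along both corners from the same edge to the other. ∎

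The congruence in this proof is Zufelt's [Zu]. Let $h$ be the shift from label $2$ to label $1$. Then $h$ has order $l$, and $\Sigma$ is a coset of $\langle h\rangle$. So the points of $\Sigma$ are equally spaced, at distance $v/l$. The same holds for every Scharlemann face of $\Lambda_S$.

A *family* is a maximal set of mutually parallel edges of $\Gamma$. By Proposition 4.1(iii), a family occupies an interval of consecutive positions at each of its two vertices.

### The edges at an outer vertex

The *mirror* of a label is $\bar x=3-x$. Every label is $x$ or $\bar x$ for a unique $x$ with $2\le x\le m+1$. Define the *depth* of both to be $x-2$. A *mirror edge* is an $x\bar x$-edge of $\Gamma$, and a *mirror end* is an end of one. We measure its shift from $x$ to $\bar x$, where $2\le x\le m+1$.

Reversing the numbering by $x\mapsto\bar x$ preserves everything above. So each statement below has a reflected version.

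Regard a label $z$ as an integer. If $(z,c)$ is not a ghost, its *partner* is the label at the other end of its edge, taken in the interval $(z-p,z)$.

**Lemma 5.3.** *Suppose that a corner of the outer walk lies on the vertex $c$ and ends at a regular label $g+1$. Let $\nu_1>\nu_2>\cdots$ be the integers below $g+1$ that represent regular labels. Suppose $g+1,\dots,g+t$ are regular.*

*Then $(g+t,c)$ is a ghost, or its partner is at least $\nu_t$. If its partner equals $\nu_t$, then $(g+s,c)$ has partner $\nu_s$ for all $1\le s\le t$.*

*Proof.* For $t=1$ this holds because outer sides cross no regular label.

Assume the statement for $t$, and put $z=g+t$. Suppose $(z+1,c)$ has partner $y'\le\nu_{t+1}$. The side $z+1\to y'$ crosses $\nu_t$. So the corner $(z,z+1)$ of $c$ lies in a bounded face. Hence $(z,c)$ is not a ghost, and its partner $y$ is at least $\nu_t$.

The side $y\to z$ is another side of the same face, and it crosses every label in $(z-p,y)$. If $y>\nu_t$, both sides cross $\nu_t$. If $y'<\nu_{t+1}$, both cross $\nu_{t+1}$. Lemma 5.1 excludes both possibilities. So $y=\nu_t$ and $y'=\nu_{t+1}$, which completes the induction. ∎

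Call the vertices of the $(m+1)$-sector *top vertices*.

**Corollary 5.4.** *Let $3\le x\le m+1$. The following statements and their reflections hold.*

(a) *Let $c\in\Sigma$. An edge of $\Gamma$ at $(x,c)$ is a mirror edge or leads to a label of smaller depth. If it is a mirror edge, then $(y,c)$ is a mirror end for $3\le y\le x$.*

(b) *If $c$ is a top vertex and $(x,c)$ is a mirror end, then so is $(y,c)$ for $x\le y\le m+1$.*

(c) *If $c$ is a vertex of the $g$-sector and $3\le g\le m$, then $(x,c)$ is not a mirror end.*

*Proof.* For (a), apply Lemma 5.3 with $g=2$. Here $\nu_t=1-t$, which is the mirror of $2+t$.

Next let $c$ lie in the $g$-sector with $3\le g\le m+1$, and let $x=g+1-t\le g$. Take the label at the other end of the edge in $(x,x+p)$. The reflected lemma bounds it above by $g+t$. In this interval the mirror of $x$ is $p+2-g+t$. This equals the bound if $g=m+1$, which gives (b). It exceeds the bound if $g\le m$, which gives (c) for $x\le g$.

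Finally let $x=g+t>g\ge3$. The partner is at least $\nu_t\ge g-1-t>3-x$. This completes (c). ∎

**Lemma 5.5.** *Let $3\le y\le m$. Suppose that $(y,c)$, $(y+1,c)$, $(\bar y,c')$ and $(\bar y-1,c')$ are mirror ends. Then the face at the corner $(y,y+1)$ of $c$ is a bigon. In particular, the mirror edges at $y$ and at $y+1$ have the same shift.*

*Proof.* The two sides adjacent to this corner together cross every label. So the face is bounded, and its other sides cross no regular label. The next corner is $(\bar y-1,\bar y)$, so all the other sides are $\bar y\to\bar y-1$. The word of the face is thus $H_yH_{\bar y-1}^{\,j}$ with $j\ge1$.

In the same way, $c'$ gives a face with word $H_y^{\,i}H_{\bar y-1}$. These two words present a cyclic group. By Lemma 3.1(b), $i=j=1$. ∎

## 6. A long family

**Proposition 6.1.** *Suppose $l\ge4$. There is a family of $x\bar x$-edges, with $3\le x\le m+1$, whose positions at $x$ form an interval $I$ satisfying*
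$$|I|\ge v-\frac{2v}{l}+1>\frac v2 .$$
*Its shift is $h$. All the faces $\varphi_t$ are bigons. For some $c\in I\cap\Sigma$, the faces at the corners $(y,y+1)$ of $c$, for $2\le y<x$, are bigons between mirror edges.*

*Proof.* A non-mirror family joins labels of different depths. Its positions at the label of smaller depth avoid $\Sigma$. For a regular label this is Corollary 5.4(a). For a pole it holds because those ends belong to $\sigma$. Hence
$$\text{a non-mirror family has at most } v/l-1 \text{ edges.}\tag{6.1}$$

Consider the lunes bounded by two mirror edges that contain at least one vertex, and no pole, in their interior. Some lune of $\sigma$ qualifies. Choose one, $\Omega$, with the fewest interior vertices, say $n$. Each interior vertex meets at most one mirror family, since two would bound a smaller lune of this kind.

Glue the two boundary edges of $\Omega$ together and shrink the vertices to points. Keep the glued edge, and one edge from each family that meets an interior vertex. This gives a bipartite graph on a sphere, with $n+2$ vertices and no bigon faces. By Euler's formula it has at most $2n$ edges. The valences of the interior vertices therefore sum to at most $2(2n-1)$. So some interior vertex meets at most three families.

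This vertex has valence $v-1>3(v/l-1)$ in $\Gamma$. By (6.1), one of its families is a mirror family, and that family has at least $v-1-2(v/l-1)$ edges. This proves the bound on $|I|$.

Since $l\ge4$, we have $|I|>2v/l$. So the family occupies at least two positions of $\Sigma$ at each end. Hence it has ends $(x,a_t)$ and $(\bar x,a_{t'+1})$ with $1\le t,t'<l$.

By Corollary 5.4(a), $(3,a_t)$ and $(0,a_{t'+1})$ are mirror ends. In (5.1) this means $i_t=1$ and $j_{t'}=1$. By Lemma 3.1(b), $\varphi_t$ is a bigon. The word $H_2H_0$ together with any other word presents a cyclic group. So the same lemma shows that all the faces (5.1) are bigons.

Put $c=a_t$. Corollary 5.4(a) and Lemma 5.5 give the remaining bigons. They show that the shift of the family is $h$. ∎

## 7. Proof of Theorem B

If $l\le3$, then $L_S\cong L(l,1)$.

If $h=\pm v/l$, consider the Heegaard torus of $L_S$ obtained by tubing $S$ along $H_1$. The curve $\partial\sigma$ meets the meridian of $H_1$ in $l$ points, and visits them in cyclic order. So again $L_S\cong L(l,1)$.

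Assume now that $l\ge4$ and $h\ne\pm v/l$. We derive a contradiction.

Take $x$ and $I$ from Proposition 6.1. Let the ghosts at labels $m+1$ and $m+2$ lie on the vertices $u$ and $u'$. Both are top vertices. Corollary 5.4(b) and its reflection give $u\notin I$ and $u'\notin I+h$.

The complement of $I$ is an interval of fewer than $2v/l$ positions. The shift $h$ is a multiple of $v/l$ other than $0$ and $\pm v/l$. So the complements of $I$ and $I+h$ are disjoint. Thus $u'\in I$ and $u\in I+h$. By Corollary 5.4(b) and Lemma 5.5, the faces at the corners $(y,y+1)$ of $u'$, for $x\le y\le m$, are bigons.

We now have two strips of bigons in $Q$. One runs from a $12$-edge to an edge of the long family. The other, possibly a single edge, runs from an edge of that family to an edge with labels $m+1,m+2$.

Put $P_S=S\cap M$. The two strips leave the long family on opposite sides of $P_S$. Join them by the rectangle of parallelism in $P_S$, and tilt this rectangle to be transverse to $P_S$. The result is an embedded rectangle $\Delta\subset M$ with two opposite sides on $\partial M$. It meets $P_S$ in $m$ parallel arcs, one joining each pair of boundary components $y,\bar y$.

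Let $H=N(K)\cup N(\Delta)$, a genus two handlebody in $S^3$, and let $W\subset M$ be its exterior. The surface $E=P_S\cap W$ is obtained by cutting $P_S$ along the $m$ arcs. It is connected and planar, and has $m\ge3$ boundary components. It is $\pi_1$-injective in $M$, and hence in $W$. Consecutive components of $\partial E$ cobound annuli in $\partial H$.

Let $\delta$ be the component of $\partial E$ coming from the poles. It bounds a once-punctured torus $F\subset\partial H$, formed from the annulus of $\partial M$ between the poles and a band running over $N(\Delta)$. Since $r$ is an integer, $\pi_1F\to\pi_1H$ is an isomorphism. So $H\cong F\times[0,1]$, and $W$ is the exterior of a genus one Seifert surface for the knot $\delta$.

This Seifert surface is incompressible. Otherwise $\delta$ would bound a disc in $W$, contradicting the injectivity of $\pi_1E$. Hence $\delta$ is nontrivial, and $\pi_1W$ injects into its knot group.

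Thus $E$ is an incompressible planar surface in the exterior of $\delta$, with at least three boundary components, all of slope $0$. It is therefore also boundary-incompressible. By the theorem of Gordon and Luecke quoted in Section 2, $S^3_0(\delta)$ has a lens space summand. This is impossible, because $H_1(S^3_0(\delta))=\mathbb Z$. ∎

## 8. Proof of Theorem A

Suppose that $S^3_r(K)$ has more than two prime summands. Then $K$ is nontrivial and not a cable, so the preceding sections apply with $\mathcal S=S\cup S^*$.

By Lemma 3.1(a), the orders $l,l^*$ of $L_S,L_{S^*}$ are coprime, and $|r|=ll^*$. The vertices of a Scharlemann face of $\Lambda_S$ form a coset of order $l$ in $\mathbb Z/v$. For $\Lambda_{S^*}$ they form a coset of order $l^*$. Neither kind of coset can contain the other.

**Lemma 8.1.** *Let $T$ be one of the following sets of corners of $\Lambda_S$:*

* *the corners of a Scharlemann face, when they contain a label $y$ of $S^*$;*
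* *the corners of a $g$-sector, when they contain a pole $y$ of $S^*$.*

*Then $\Lambda_{S^*}$ has a Scharlemann face whose vertices are all vertices of $T$. The same holds with $S$ and $S^*$ exchanged.*

*Proof.* No end with label $y$ in these corners is a ghost. Its edge ends at a corner of $T$. In the first case this is clear. In the second, the edge would otherwise separate two ghosts of $S$ in the unbounded face of $\Lambda^\circ$, contrary to Lemma 5.1.

Following these edges, we find a $y$-cycle inscribed in the face containing $T$. The polygon it bounds contains no ghost of $S$. So it is a union of bounded faces of $\Lambda$, and contains no vertices.

Suppose the polygon contains $e$ edges of $\Lambda_{S^*}$. They cut it into $e+1$ faces, and at most $e$ sides of these faces cross $y$. Take a face with no such side. Around it, the starting labels of the corners never increase, so they are constant. It is therefore a Scharlemann face. ∎

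By the first case of the lemma, no label of either sphere lies between the two poles of the other. So both poles of $S^*$ lie in a single corner $(g,g+1)$ of the labelling by $S$, with $g\ne1$.

Assume $|r|\ne6$. Name the spheres so that $l\ge4$. After reflecting the labels if necessary, we have $2\le g\le m+1$. Take $x$ and $I$ from Proposition 6.1. Since $|I|>v/2\ge v/l^*$,
$$\text{both } I \text{ and } I+h \text{ meet every coset of order } l^*.\tag{8.1}$$

**Case 1: $3\le g\le m$.** By Lemma 8.1, the vertices of the $g$-sector include a coset of order $l^*$. By Corollary 5.4(c), none of them lies in $I$. This contradicts (8.1).

**Case 2: $g=m+1$.** Now the top vertices include a coset of order $l^*$. By (8.1), there are top vertices in both $I$ and $I+h$. By Corollary 5.4(b) and Lemma 5.5, the edges with labels $m+1,m+2$ have shift $h$.

Consecutive top vertices are joined by such edges. So all top vertices lie in one coset of $\langle h\rangle$. This coset has order $l$ and contains a coset of order $l^*$, which is impossible.

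**Case 3: $g=2$.** Each bigon $\varphi_t$ contains the poles of $S^*$ in its corner $(2,3)$, which lies on $a_t$. The bigon contains no ghosts, and $G_Q$ has no monogons. So the edges of $\Lambda_{S^*}$ inside it run in parallel from one corner to the other.

Fix a pole $y$ of $S^*$. It follows that the edges at $(y,a_1),\dots,(y,a_{l-1})$ all lead to the same regular vertex of $S^*$. Take a Scharlemann face $\sigma^*$ of $\Lambda_{S^*}$. These $l-1$ edges lie in a single lune of $\sigma^*$. So $a_1,\dots,a_{l-1}$ lie in an interval of $v/l^*-1<v/2$ positions.

But an interval containing $l-1$ points of $\Sigma$ has at least $(l-2)v/l+1>v/2$ positions. This is a contradiction.

Hence $|r|=6$ and $\{l,l^*\}=\{2,3\}$. ∎

**Remark.** For $l=3$, the count in Proposition 6.1 gives only $|I|>v/3$. An interval of that size can miss a coset of order two. This is why the argument does not exclude $r=\pm6$.

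## References

[BD] H. Bodish and R. DeYeso III, *Obstructing reducible surgeries: slice genus and thickness bounds*, Michigan Math. J. (2025), doi:10.1307/mmj/20226325.

[De] R. DeYeso III, *Thin knots and the cabling conjecture*, Algebr. Geom. Topol. 25 (2025), 4547–4583.

[Ga] D. Gabai, *Foliations and the topology of 3-manifolds. III*, J. Differential Geom. 26 (1987), 479–536.

[GS] F. González-Acuña and H. Short, *Knot surgery and primeness*, Math. Proc. Cambridge Philos. Soc. 99 (1986), 89–102.

[Go] C. McA. Gordon, *Dehn surgery and satellite knots*, Trans. Amer. Math. Soc. 275 (1983), 687–708.

[GL1] C. McA. Gordon and J. Luecke, *Only integral Dehn surgeries can yield reducible manifolds*, Math. Proc. Cambridge Philos. Soc. 102 (1987), 97–101.

[GL2] C. McA. Gordon and J. Luecke, *Knots are determined by their complements*, J. Amer. Math. Soc. 2 (1989), 371–415.

[Gre] J. E. Greene, *L-space surgeries, genus bounds, and the cabling conjecture*, J. Differential Geom. 100 (2015), 491–506.

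[Gro] C. Grove, *Cabling conjecture for small bridge number*, arXiv:1507.01317.

[Hof] J. A. Hoffman, *There are no strict great x-cycles after a reducing or P² surgery on a knot*, J. Knot Theory Ramifications 7 (1998), 549–569.

[H1] J. Howie, *A proof of the Scott–Wiegold conjecture on free products of cyclic groups*, J. Pure Appl. Algebra 173 (2002), 167–176.

[H2] J. Howie, *Can Dehn surgery yield three connected summands?*, Groups Geom. Dyn. 4 (2010), 785–797.

[LOT] S. Lee, S. Oh and M. Teragaito, *Reducing Dehn fillings and small surfaces*, arXiv:math/0303156.

[MS] D. Matignon and N. Sayari, *Longitudinal slope and Dehn fillings*, Hiroshima Math. J. 33 (2003), 127–136.

[Me] J. Meier, *A note on cabled slice knots and reducible surgeries*, Michigan Math. J. 66 (2017).

[Mo] L. Moser, *Elementary surgery along a torus knot*, Pacific J. Math. 38 (1971), 737–745.

[Pa] W. Parry, *All types implies torsion*, Proc. Amer. Math. Soc. 110 (1990), 871–875.

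[Sa] N. Sayari, *The reducibility of surgered 3-manifolds and homology 3-spheres*, Topology Appl. 87 (1998).

[Sc] M. Scharlemann, *Producing reducible 3-manifolds by surgery on a knot*, Topology 29 (1990), 481–500.

[VS] L. G. Valdez Sánchez, *Dehn fillings of 3-manifolds and non-persistent tori*, Topology Appl. 98 (1999).

[Zu] N. Zufelt, *Divisibility of great webs and reducible Dehn surgery*, arXiv:1410.3442.
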